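\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.2in]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\rth}{\R^3}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\ve}{\varepsilon}
\newcommand{\Xr}{X_{\rm reg}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Flux}{\operatorname{Flux}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{The rigidity conjecture for complete embedded\\ constant mean curvature surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove Meeks' conjecture that the helicoid is the only complete, embedded constant mean curvature surface in $\rth$ which admits a noncongruent isometric immersion with the same mean curvature. No assumption is made on genus, curvature or properness. It follows that every intrinsic isometry of a complete, embedded constant mean curvature surface is the restriction of an isometry of $\rth$.

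\vspace{.1cm}\noindent{\it Mathematics Subject Classification:} Primary 53A10, Secondary 49Q05, 53C42
\end{abstract}

\section{Introduction.}

This paper concerns the extent to which a complete embedded surface of constant mean curvature in $\rth$ is determined by its metric. Surfaces are connected, and {\it embedded} means injectively immersed, not necessarily properly. A surface $M\subset\rth$ with constant mean curvature $H$ is {\it rigid} if every isometric immersion of $M$ into $\rth$ with constant mean curvature $\pm H$ is congruent to the inclusion, that is, differs from it by an isometry of $\rth$.

A simply-connected surface which is not totally umbilic is never rigid, because of its associate family. The helicoid is the familiar complete embedded example. We show that there is no other.

\begin{theorem}[Rigidity Theorem]\label{A}
Every complete, embedded constant mean curvature surface in $\rth$, other than a helicoid, is rigid.
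\end{theorem}

\begin{theorem}[Isometry Extension Theorem]\label{B}
Every intrinsic isometry of a complete, embedded constant mean curvature surface in $\rth$ extends to an isometry of $\rth$.
\end{theorem}

Both statements were conjectured by Meeks; see the introduction of \cite{MT} for their history. Choi, Meeks and White \cite{CMW} proved rigidity for properly embedded minimal surfaces with more than one end. Meeks and Tinaglia \cite{MT} proved Theorem~\ref{A} for minimal surfaces of finite genus. For $H\ne0$ they proved it when the curvature is bounded and the genus or the area has subquadratic growth along a sequence of balls. For finite genus and unbounded curvature they obtained Theorem~\ref{B} up to a subgroup of index two. Smyth and Tinaglia \cite{ST} showed that the noncongruent isometric immersions with a given mean curvature form a finite set or a circle. Meeks, P\'erez and Ros \cite[Corollary 5.5]{MPR} reduced the minimal case to properly embedded surfaces with one end and infinite genus.

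A minimal surface can only fail to be rigid if the integral of the conormal along each closed curve, its {\it flux}, vanishes. The minimal case of Theorem~\ref{A} is thus a consequence of the following result.

\begin{theorem}[Nonzero Flux Theorem]\label{C}
A complete, orientable, embedded minimal surface in $\rth$ with zero flux is a plane or a helicoid.
\end{theorem}

The proofs have three parts. The central one, in Section~\ref{s4}, finds a curve with nonzero flux on any properly embedded minimal surface of positive genus. The curve lies in the boundary of an area-minimizing free boundary surface in the complement. In Section~\ref{s5} we treat $H\neq0$ with bounded curvature, by adapting to noncompact domains the argument with which Ros \cite{Ros1} deduced his congruence theorem from Reilly's formula. In Section~\ref{s6} we show that a nonrigid surface has positive injectivity radius, which reduces the general case to these two. That section follows the blow-up strategy of \cite{MT,MPR} and relies on the theory of embedded disks of Colding and Minicozzi \cite{CM}, in the form given to it for all $H\geq 0$ by Meeks and Tinaglia.

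\section{Background on embedded $H$-surfaces.}

An {\it $H$-surface} is an oriented embedded surface with constant mean curvature $H\ge0$, and an {\it $H$-disk} is one homeomorphic to a closed disk. We write $N$ for the unit normal, $A=-dN$ for the shape operator, so that $\operatorname{tr}A=2H$, and $K$ for the Gaussian curvature. Extrinsic balls are denoted by $\B$ and intrinsic balls by $B$. The closure of the component of $\Sigma\cap\B(x,R)$ through $x$ is denoted by $\Sigma(x,R)$.

The next theorem collects results of Meeks and Tinaglia. Item 1 is Theorem 1.1 of \cite{MTchord}. Items 2, 3 and 5 are contained in Theorem 1.2, Corollary 2.6 and Theorem 1.1 of \cite{MTlam}; see also \cite{MTone}. Item 4 is recorded as Corollary 2.3 of \cite{MTchord}, and item 6 is the extrinsic curvature estimate of \cite{MTcurv}.

\begin{theorem}\label{disks}
There are constants $\delta_1,\ve_1\in(0,\frac12)$ and $C_1>1$ such that the following hold for $H$-disks $\Sigma,\Sigma_n$.
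\begin{enumerate}
\item If $\overline B(x,R)\subset\Sigma-\partial\Sigma$, then $\Sigma(x,\delta_1R)$ is a disk contained in $B(x,R/2)$, with boundary in $\partial\B(x,\delta_1R)$.
\item If $B(x,C_1R)\subset\Sigma-\partial\Sigma$, $0<r<R$ and $|A|(x)>1/r$, then $d_\Sigma(x,y)\le\frac32|x-y|+3r$ for $y\in B(x,R)$.
\item Let $\Delta\subset\overline\B(x,R)$ be a compact surface through $x$ with $\partial\Delta\subset\partial\B(x,R)$ and $|A_\Delta|\le1/R$. If $\Sigma$ is disjoint from $\Delta$ and $\partial\Sigma$ is disjoint from $\B(x,R)$, then $|A|\le C_1/R$ on $\Sigma\cap\B(x,\ve_1R)$.
\item If $\Sigma_1,\Sigma_2,\Sigma_3$ are pairwise disjoint, meet $\B(x,\ve_1R)$ and have their boundaries outside $\B(x,R)$, then $|A|\le C_1/R$ on their intersections with $\B(x,\ve_1R)$.
\item If $0\in\Sigma_n$, $\partial\Sigma_n\cap\B(0,n)=\emptyset$ and $|A_{\Sigma_n}|(0)\to\infty$, then a subsequence converges to a foliation of $\rth$ by planes, away from the line through $0$ orthogonal to them. Off this line the curvature is locally bounded and the local graphs converge smoothly.
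\item If $H>0$, then $|A|(x)$ is bounded in terms of positive lower bounds for $H$ and for $\dist_{\rth}(x,\partial\Sigma)$.
\end{enumerate}
\end{theorem}

We also need the following global results.

\begin{theorem}\label{glob}
\begin{enumerate}
\item \cite{MR2} A complete embedded minimal surface in $\rth$ with positive injectivity radius is proper.
\item \cite{MR1} A simply-connected, properly embedded minimal surface in $\rth$ is a plane or a helicoid.
\item \cite{CMW} A properly embedded minimal surface in $\rth$ with more than one end has nonzero flux.
\item \cite{CKMR} On a properly immersed minimal surface with nonempty boundary which lies in a halfspace, bounded harmonic functions are determined by their boundary values.
\item \cite{MTreg} A complete $H$-surface $M$ with $H>0$ and bounded curvature is proper. For some $\tau>0$, the map $(x,t)\mapsto x+tN(x)$ embeds $M\times[0,\tau]$ in the closed mean convex side of $M$.
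\item \cite{FS,Sch} An orientable stable minimal surface in $\rth$ satisfies $|A|(x)\le C/r$ whenever $B(x,r)$ has compact closure in its interior, with $C$ universal. If it is complete, it is a plane.
\end{enumerate}
\end{theorem}

\section{Background on associate immersions.}

Let $M$ be an $H$-surface with position vector $x$ and complex structure $J=N\times{}$, and let $A_0=A-H\,{\rm Id}$. Suppose that $f\colon M\to\rth$ is an isometric immersion with mean curvature $\pm H$ which is not congruent to the inclusion. After a reflection we may assume that its mean curvature is $H$ with respect to its oriented normal $\wt N$. By the theorems of Calabi and Lawson (see \cite[Section 3]{MT} or \cite[Section 3]{ST}), $A_0\not\equiv0$ and the shape operator of $f$ is
\begin{equation}\label{assoc}
\wt A=H\,{\rm Id}+e^{\theta J}A_0
\end{equation}
for a constant $\theta\in(0,2\pi)$. If $H=0$, then also $\theta\ne\pi$. For a closed curve $\gamma$ in $M$ we set $\Flux(\gamma)=\int_\gamma N\times dx$. We do not include the usual correction term, which would make this a homology invariant when $H>0$.

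\begin{lemma}\label{short}
If an $H$-surface is not rigid, then every closed curve $\gamma$ in it satisfies
\begin{equation}\label{star}
|\Flux(\gamma)|\le H\operatorname{Length}(\gamma)^2 .
\end{equation}
Nonorientable minimal surfaces are rigid.
\end{lemma}

\begin{proof}
Define $G\colon M\to SO(3)$ by $GN=\wt N$ and $GV=df(e^{\theta J}V)$ for tangent vectors $V$. Since $df\circ e^{\theta J}$ preserves the Levi-Civita connection, the skew form $G^{-1}dG$ has no block from tangent vectors to tangent vectors. By \eqref{assoc},
$$G^{-1}dG\,N=G^{-1}d\wt N-dN=H(1-e^{-\theta J})\,dx.$$
Hence $G^{-1}dG$ is the cross product with
$$\xi=H\big((1-\cos\theta)\,N\times dx-\sin\theta\,dx\big).$$
On unit vectors, $|\xi|^2=2H^2(1-\cos\theta)$.

Let $H>0$, let $\gamma$ have length $L$, and normalize $G(\gamma(0))={\rm Id}$. Then $\|G(\gamma(s))-{\rm Id}\|\le|\xi|s$ and $\int_\gamma dG=0$. Therefore
$$H(1-\cos\theta)|\Flux(\gamma)|=\Big\|\int_\gamma({\rm Id}-G)\,G^{-1}dG\Big\|\le\tfrac12|\xi|^2L^2=H^2(1-\cos\theta)L^2.$$

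If $H=0$, then $G$ is constant and $df=G(\cos\theta\,dx-\sin\theta\,N\times dx)$ with $\sin\theta\neq0$. As $df$ is exact, the flux vanishes. For a nonorientable minimal surface the same formula holds on the orientable double cover. The deck transformation fixes $dx$ and $df$ and reverses $N$, which forces $\sin\theta=0$.
\end{proof}

\section{The flux of properly embedded minimal surfaces.}\label{s4}

\begin{theorem}\label{proper}
A properly embedded minimal surface in $\rth$ with zero flux is a plane or a helicoid.
\end{theorem}

Let $D$ be an oriented minimal surface with boundary, with unit normal $\nu$, and let $k$ be the geodesic curvature of $\partial D$. Set
$$Q(u)=\int_D\big(|\nabla u|^2+2Ku^2\big)+\int_{\partial D}k\,u^2 .$$
We write $Q\ge0$ if $Q(u)\geq0$ for all compactly supported Lipschitz functions $u$, which need not vanish on $\partial D$.

Suppose $D$ meets a minimal surface $M$ orthogonally along $\partial D$. Then $k$ is the normal curvature of $M$ along $\partial D$, with respect to the normal pointing into $D$, and $-k$ is its normal curvature in the direction $\nu$. So $Q$ is the second variation of area for the free boundary problem. Moreover, $\nu$ is a conormal of $M$ along $\partial D$.

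Harmonic forms have been used as test functions before, notably by Ros \cite{Ros2}. In the next lemma they are manufactured from the vanishing of the flux.

\begin{lemma}\label{key}
If $D$ is compact and $Q\ge0$, then $\int_\Gamma\nu\,ds\neq0$ for some component $\Gamma$ of $\partial D$.
\end{lemma}

\begin{proof}
Otherwise there is a map $y\colon\partial D\to\rth$ with $dy=\nu\,ds$. Extend $y$ harmonically to $D$. Then $\Phi=2\partial y$ is a holomorphic $\C^3$-valued $1$-form, and $\operatorname{Re}\Phi(T)=\nu$ for the positive unit tangent $T$ of $\partial D$.

Given a local positive orthonormal frame $e_1,e_2$, let $\epsilon=(e_1-ie_2)/\sqrt2$. Using the complex bilinear dot product, define
$$q=\Phi(e_1)\cdot\epsilon,\qquad a=\Phi(e_1)\cdot\nu,\qquad f=\Phi(e_1)\cdot\bar\epsilon .$$
Rotating the frame by an angle $t$ multiplies these by $e^{2it}$, $e^{it}$ and $1$. So they are sections of the $m$-th power of the canonical bundle for $m=2,1,0$.

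Write $\nabla'=\nabla_\epsilon$, $\nabla''=\nabla_{\bar\epsilon}$ and $\kappa=-K\ge0$. Let $b=\langle A_D\bar\epsilon,\bar\epsilon\rangle$, so that $|b|^2=\kappa$. In a frame which is parallel at a given point, minimality shows that the Euclidean derivatives of $\epsilon,\nu,\bar\epsilon$ in the direction $\bar\epsilon$ are $0$, $-b\epsilon$, $b\nu$. Since $\Phi$ is holomorphic,
\begin{equation}\label{dbar}
\nabla''q=0,\qquad\nabla''a=-bq,\qquad\nabla''f=ba .
\end{equation}
For a section $\sigma$ of the $m$-th power, Stokes' theorem applied to $\operatorname{Im}(\bar\sigma\nabla\sigma)$ gives
\begin{equation}\label{stokes}
\int_D\big(|\nabla'\sigma|^2-|\nabla''\sigma|^2-m\kappa|\sigma|^2\big)+m\int_{\partial D}k|\sigma|^2=\int_{\partial D}\operatorname{Im}(\bar\sigma\,d\sigma),
\end{equation}
where on the right $\sigma$ is expressed in the frame with $e_1=T$.

In that frame $\Phi(T)=\nu+iw$ with $w$ real. Hence $a=1+i\,w\cdot\nu$ and $f=-\bar q$ on $\partial D$. The right side of \eqref{stokes} therefore vanishes for $a$, and its values for $q$ and $f$ cancel. With \eqref{dbar} we obtain
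\begin{align}
\int_D\big(|\nabla'a|^2-\kappa|q|^2-\kappa|a|^2\big)+\int_{\partial D}k|a|^2&=0,\label{ida}\\
\int_D\big(|\nabla'q|^2-2\kappa|q|^2+|\nabla'f|^2-\kappa|a|^2\big)+2\int_{\partial D}k|q|^2&=0.\label{idq}
\end{align}
Any section satisfies $|\nabla|\sigma||^2\le\frac12(|\nabla'\sigma|+|\nabla''\sigma|)^2$ almost everywhere. Thus $2|\nabla|q||^2\le|\nabla'q|^2$ and $|\nabla|a||^2\le|\nabla'a|^2+\kappa|q|^2$. Now \eqref{ida} and \eqref{idq} yield
$$Q(|a|)\le\int_D\kappa\big(2|q|^2-|a|^2\big),\qquad
2Q(|q|)\le\int_D\kappa\big(|a|^2-2|q|^2\big)-\int_D|\nabla'f|^2 .$$
The right sides have nonpositive sum and $Q\ge0$, so $Q(|a|)=0$.

Consequently $|a|$ is a nonnegative weak solution of $\Delta u=2Ku$. It is at least $1$ on $\partial D$, so it is positive everywhere. The real $1$-form $\operatorname{Re}(\Phi\cdot\nu)$ then has no zeros and equals $1$ on $T$, and hence $\chi(D)=0$. By Gauss--Bonnet, $0\le Q(1)=\int_DK$. So $D$ is planar and $\nu$ is constant, which contradicts $\int_\Gamma\nu\,ds=0$.
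\end{proof}

To produce a compact $D$ we need a free boundary version of the fact, due to Gromov and Lawson \cite{GL}, that complete noncompact stable minimal surfaces have infinite area in nonnegative scalar curvature. We use the conformal change of metric of Fischer-Colbrie \cite{FC}. If $\rho=e^\varphi$ satisfies $\Delta\rho\le2K\rho$ on a minimal surface with metric $g$, then the curvature of $\wh g=e^{2\varphi}g$ satisfies
\begin{equation}\label{Khat}
e^{2\varphi}\wh K=K-\Delta\varphi\ge|\nabla\varphi|^2-K\ge|\nabla\varphi|^2 .
\end{equation}

\begin{lemma}\label{ode}
Let $\wh g=e^{2\varphi}g$ be a metric on a surface with $e^{2\varphi}\wh K\ge|\nabla\varphi|^2$. Parametrize a $\wh g$-geodesic by $g$-arclength $t\in[0,T)$, and suppose it carries a normal Jacobi field of $\wh g$-length $e^j>0$. Then
\begin{equation}\label{jac}
j''+j'^2-j'\varphi'+e^{2\varphi}\wh K=0 .
\end{equation}
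If $2\le T\le\infty$, then for both $\psi=\varphi$ and $\psi=j-\varphi$,
\begin{equation}\label{grow}
\int_0^{T/2}e^\psi dt\ge(T/2)^{1/4}\int_0^1e^\psi dt .
\end{equation}
In particular, if all divergent minimizing $\wh g$-geodesics from some point have infinite $g$-length, then $\wh g$ is complete.
\end{lemma}

\begin{proof}
Equation \eqref{jac} is the Jacobi equation in the parameter $t$. For either choice of $\psi$ it gives $j''+j'^2-j'\psi'+\psi'^2\le0$. Hence $j''\le-\frac34j'^2$, and so $j'\ge-4/(3(T-t))$.

With $w=e^\psi$ it also gives $(wj')'\le-w(j'-\psi')^2$. Therefore
$$(t^2wj'-2tw)'\le w\big(2t(j'-\psi')-t^2(j'-\psi')^2-2\big)\le-w .$$
For $t\le T/2$ we get $\int_0^tw\le tw(2-tj')\le4tw$, which integrates to \eqref{grow}.

If $\wh g$ is incomplete, a divergent minimizing geodesic of finite $\wh g$-length issues from any given point. It has no conjugate points. If its $g$-length were infinite, then \eqref{grow} with $\psi=\varphi$, applied to a terminal subarc, would make its $\wh g$-length infinite.
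\end{proof}

\begin{lemma}\label{area}
If $D$ is complete as a metric space, has finite area and satisfies $Q\ge0$, then $D$ is compact.
\end{lemma}

\begin{proof}
Suppose not. As in \cite{FS}, a limit of normalized first eigenfunctions of $Q$ on an exhaustion of $D$ is a smooth function $\rho=e^\varphi>0$ with $\Delta\rho\le2K\rho$ and with outward derivative $-k\rho$ on $\partial D$. The boundary is geodesic for $\wh g=\rho^2g$.

Double $D$ across its boundary, if there is one. On the double, $\wh g$ is of class $C^{2,1}$, as one sees in boundary isothermal coordinates, and $\varphi$ is locally Lipschitz. By \eqref{Khat}, the proof of Lemma~\ref{ode} applies, with its inequalities holding almost everywhere. Since $g$ is complete, so is $\wh g$.

Fix a small closed disk $E$ and a distant point $p$, at $g$-distance $T_p$ from $E$. Let $\mathcal J\,dr\,d\vartheta$ be the $\wh g$-area element in $\wh g$-polar coordinates about $p$, and set
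$$m(\vartheta)=\int e^{-2\varphi}\mathcal J\,dr,$$
the integral being taken up to the cut point.

Given $z\in E$ off the cut locus, with angular coordinate $\vartheta$, apply \eqref{grow} to the minimizing geodesic from $z$ to $p$, with $e^j=\mathcal J/\mathcal J(z)$ and $\psi=j-\varphi$. Since $\mathcal J$ is concave in $r$, we have $e^j\ge\frac12$ for $t\le1$ once $p$ is far away. Hence $m(\vartheta)\ge c\,T_p^{1/4}\mathcal J(z)$, with $c>0$ independent of $z$ and $p$. Integrating over $E$ with respect to $dr\,d\vartheta$ gives
$$c\,T_p^{1/4}\operatorname{Area}_{\wh g}(E)\le\operatorname{diam}_{\wh g}(E)\int m\,d\vartheta\le2\operatorname{diam}_{\wh g}(E)\operatorname{Area}_g(D).$$
This fails as $T_p\to\infty$.
\end{proof}

\noindent{\bf Proof of Theorem~\ref{proper}.}
Let $M$ be properly embedded with zero flux. It has one end by item 3 of Theorem~\ref{glob}. By item 2 it suffices to show that it has genus zero.

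Otherwise there are simple closed curves $\alpha,\beta\subset M$ which cross exactly once. Push $\alpha$ off $M$ to either side. The linking numbers of the two resulting curves with $\beta$ differ by one. So one of these curves, lying in a component $W$ of $\rth-M$, has linking number $l\ne0$. Let $\omega$ be a closed $2$-form with compact support in $W$ which is Poincar\'e dual to that curve.

Consider the integer rectifiable $2$-currents $S$ of finite mass in $W$ which have no boundary in the open set $W$ and satisfy $S(\omega)=l$. The part in $W$ of a Seifert surface for $\beta$ is such a current. Since $\omega$ has compact support, the Federer--Fleming compactness theorem provides one of least mass, and it is not zero.

This current minimizes area in its homology class relative to $M$. By interior regularity and Gr\"uter's free boundary regularity theorem \cite{Gr}, the closure of its support is a disjoint, locally finite union of smooth, oriented, properly embedded minimal surfaces in $\overline W$. They meet $M$ orthogonally along their boundaries.

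Let $D$ be one of them. It is complete and has finite area. Flows tangent to $M$ preserve the constraint, so $Q\ge0$. By Lemma~\ref{area}, $D$ is compact. By Lemma~\ref{key}, some component of $\partial D$ has nonzero flux in $M$, a contradiction.\qed

\section{Surfaces with $H>0$ and bounded curvature.}\label{s5}

\begin{theorem}\label{bdd}
A complete $H$-surface $M$ with $H>0$ and bounded curvature is rigid.
\end{theorem}

Let $W$ be the closed mean convex side of $M$ and let $d=\dist(\cdot,M)$ on $W$. Take $\tau$ as in item 5 of Theorem~\ref{glob}, with $\tau|A|\le\frac12$. The set $\{d\le\tau\}$ is a collar of $M$, on which the nearest point projection is $2$-Lipschitz. In particular, the area of $M$ grows at most cubically. Comparison with balls gives $d\le1/H$, and $\Delta d\le-2H$ in the barrier sense. All covariant derivatives of $A$ are bounded, by elliptic estimates.

Let $d_W$ be the path metric of $W$. The next lemma is a variant of the comparison argument of Ros and Rosenberg \cite{RR}.

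\begin{lemma}\label{dW}
For every $\Lambda$ there is a $C$ such that points $p,q\in M$ with $d_W(p,q)\le\Lambda$ satisfy $d_M(p,q)\le C$.
\end{lemma}

\begin{proof}
Otherwise let $\ell<\infty$ be the infimum of $\liminf d_W(p_n,q_n)$ over all sequences in $M$ with $d_M(p_n,q_n)\to\infty$. A diagonal sequence attains it, and the collar shows that $\ell>0$.

Let $m_n$ be the midpoint of a path in $W$ of length $\ell+o(1)$ from $p_n$ to $q_n$. Then $d(m_n)\to\ell/2$. Indeed, a nearest point of $M$ to $m_n$ is intrinsically far from $p_n$ or from $q_n$, so a smaller limit would contradict the choice of $\ell$.

Translate $m_n$ to $0$ and pass to a subsequence. Small intrinsic disks about $p_n$ and $q_n$ converge to $H$-disks $P$ and $P'$. These lie outside $\B(0,\ell/2)$ and touch its boundary at $p=\lim p_n$ and $q=\lim q_n$. The two halves of the path converge to radii of this ball and start in the collar, so the normals at $p$ and $q$ point into the ball.

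For small $s>0$, consider the parallel surfaces at distance $s$ from $P$ and $P'$. Near $p+sN(p)$ and $q+sN(q)$ they lie inside the ball. A chord between them, together with two normal segments, is a limit of paths in $W$, so the chord has length at least $\ell-2s$. The chord from $p+sN(p)$ to $q+sN(q)$ has length at most $\ell-2s$. It is therefore part of a diameter, and it locally minimizes the distance between the two parallel surfaces. This is impossible, because both have mean curvature at least $H>0$ with normals pointing along the chord towards each other.
\end{proof}

\noindent{\bf Proof of Theorem~\ref{bdd}.}
Suppose $f\colon M\to\rth$ is as in \eqref{assoc}. We first extend $f$ to a harmonic map $u\colon W\to\rth$ whose derivatives of each positive order are bounded.

Let $\pi\colon W\to M$ be a Borel choice of nearest point. By Lemma~\ref{dW} and the bound on $d$, the oscillation of $f\circ\pi$ on balls contained in $W$ is uniformly bounded. Mollify $f\circ\pi$ at scale $\tau/4$ on $\{d>\tau/4\}$, and patch the result to $f\circ\pi$ inside the collar with a cutoff function of $d$. This gives a smooth extension $v$ of $f$ with bounded derivatives of each positive order.

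Now solve $\Delta z=-\Delta v$ with zero boundary values on an exhaustion of $W$. Multiples of $\pm d$ are barriers, so a subsequence converges to a bounded solution vanishing on $M$. By the Schauder estimates, $u=v+z$ is as required.

For vectors $V,V'$ tangent to $M$ we have
\begin{equation}\label{hess}
\nabla^2u(V,V')=\langle\wt AV,V'\rangle\wt N-\langle AV,V'\rangle\,u_N .
\end{equation}
Since $u$ is harmonic, $\nabla^2u(N,N)=2H(u_N-\wt N)$. Also $\nabla^2u(V,N)=V(u_N)+df(AV)$. Summing over the components of $u$, and using that $f$ is isometric, we find on $M$ that
$$\sum_i\nabla^2u_i(\nabla u_i,N)=\langle df,du_N\rangle+2H+2Hu_N\cdot(u_N-\wt N).$$

Let $\eta=\exp(-\ve\sqrt{1+|x|^2})$ with $0<\ve<1$. Multiply the identity $\operatorname{div}(\nabla^2u_i\,\nabla u_i)=|\nabla^2u_i|^2$ by $\eta$ and integrate over $W$. Then integrate by parts on $M$, using $\Delta_Mf=2H\wt N$. The result is a weighted Reilly formula:
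$$\int_W\eta|\nabla^2u|^2+2H\int_M\eta|u_N-\wt N|^2=\int_Mu_N\cdot df(\nabla^M\eta)-\sum_i\int_W\nabla^2u_i(\nabla u_i,\nabla\eta).$$
We have $|\nabla\eta|\le\ve\eta$, and the normal map on $M\times[0,1/H]$ covers $W$ with bounded Jacobian. So the right side is at most $C\ve\int_M\eta$. Hence the function
$$e(x)=|u_N-\wt N|^2(x)+\int_0^\tau|\nabla^2u|^2(x+tN)\,dt$$
satisfies $\int_M\eta e\le C\ve\int_M\eta$, with $C$ independent of $\ve$.

Intrinsic unit balls have bounded area, and $\eta$ varies on them by a bounded factor. By Fubini's theorem, there are therefore points $p_k\in M$ with $\int_{B(p_k,1)}e\to0$. The derivative bounds imply that $\nabla^2u$ and $u_N-\wt N$ tend to zero uniformly on $B(p_k,\frac12)$. By \eqref{hess} and \eqref{assoc}, so does $|\wt A-A|=2\sin(\theta/2)|A_0|$.

A subsequence of the pointed surfaces $(M-p_k,0)$ thus converges to a complete immersed surface of mean curvature $H$ which is umbilic on an open set. By analyticity this limit is a round sphere. As the limit is compact, $M$ is compact and is itself a round sphere, contrary to $A_0\not\equiv0$.\qed

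\section{The injectivity radius of a nonrigid surface.}\label{s6}

\begin{theorem}\label{inj}
A complete $H$-surface satisfying \eqref{star} has positive injectivity radius.
\end{theorem}

The proof occupies this section. Let $I$ be the injectivity radius function, and suppose that $I(q_n)\to0$. Let $p_n$ maximize $(1-d(q_n,\cdot))/I$ on $\overline B(q_n,1)$. Translate $p_n$ to $0$ and dilate by $1/I(p_n)$. We obtain $H_n$-surfaces $M_n$ which satisfy \eqref{star}, with
$$H_n\to0,\qquad I(0)=1,\qquad I\ge\tfrac12\ \text{ on }B(0,R_n),\qquad R_n\to\infty .$$
Since $K\le H_n^2$, there is a geodesic loop $\gamma_n$ of length $2$ based at $0$. Closed intrinsic balls of radius $2/5$ centered in $B(0,R_n)$ are $H_n$-disks, so Theorem~\ref{disks} applies to them.

\subsection*{The limit space.}

The limit may have infinitely many coincident sheets, and we use an ultralimit to keep them apart. Fix a nonprincipal ultrafilter on $\mathbb N$. Limits in $n$ are taken along it, and statements about $M_n$ are understood to hold for a set of $n$ belonging to it.

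Let $X$ be the set of sequences $x=(x_n)$, $x_n\in M_n$, with $\lim|x_n|<\infty$ and $\lim(R_n-d(0,x_n))=\infty$. Put $d(x,y)=\lim d_{M_n}(x_n,y_n)\in[0,\infty]$ and identify sequences at distance zero. A {\it galaxy} is a maximal set of points at finite distance from each other. It is a pointed ultralimit of the $M_n$, hence a complete geodesic space. The map $F(x)=\lim x_n\in\rth$ is $1$-Lipschitz.

We use the usual diagonal principle. Suppose $(y^i_k)_k$, $i\in\mathbb N$, are sequences in $X$ for which all $F(y^i_k)$ and $d(y^i_k,y^j_k)$ have limits as $k\to\infty$. Then there are points $y^i\in X$ realizing these limits, a constant sequence giving its own value. To obtain $y^i$, take the $n$-th term of $y^i_{k(n)}$, with $k(n)\to\infty$ slowly. Applied to a uniformly separated sequence, the principle shows:
\begin{equation}\label{P}
\text{if $F^{-1}(z)$ is finite and $F(y_k)\to z$, then $y_k$ has a convergent subsequence.}
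\end{equation}

A point $x\in X$ is {\it regular} if $|A|$ is bounded, uniformly in $n$, on $B(x_n,r)$ for some $r>0$. Otherwise it is {\it singular}, and it has a representative with $|A|(x_n)\to\infty$. The regular set $\Xr$ is open. It is a disjoint union of smooth surfaces, on which $F$ is a minimal isometric immersion with normal $N=\lim N_n$.

By \eqref{star}, the limit of $\int N_n\times dx$ along paths of bounded length in $M_n$ depends only on their endpoints. So each galaxy carries a $1$-Lipschitz map $Y$ to $\rth$ with
$$dY=N\times dF\quad\text{on }\Xr .$$

\begin{lemma}\label{basic}
\begin{enumerate}
\item If $y$ is regular, then $F(y)$ has a neighborhood whose preimage is regular with bounded curvature. If $F(y')=F(y)$, then $F$ maps neighborhoods of $y$ and $y'$ onto the same surface.
\item A fiber of $F$ which contains a singular point has at most two points.
\item There is a $\delta\in(0,\frac13)$ such that
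\begin{equation}\label{ca}
d(x,y)\le\tfrac32|F(x)-F(y)|\qquad\text{if $x$ is singular and $d(x,y)\le\delta$.}
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
For small $R$, $M_n(y_n,R)$ is an almost flat graph. If $|y_n'-y_n|<R/10$, then $M_n(y'_n,R/2)$ is a disk by item 1 of Theorem~\ref{disks}. It is either contained in this graph or disjoint from it, and in the second case item 3 bounds its curvature near $y_n$. Limit disks cannot cross, since $M_n$ is embedded. By the maximum principle they coincide locally where they meet. This proves item 1.

Three distinct points in a fiber are centers of disjoint disks of a fixed size, by item 1 of Theorem~\ref{disks}. They are then regular by item 4 of that theorem. Finally, \eqref{ca} follows from its item 2.
\end{proof}

Thus we may speak of {\it regular} and {\it singular values} of $F$. The images of the components of $\Xr$ are injectively immersed minimal surfaces, which we call {\it leaves}, and two leaves are equal or disjoint. By item 1 and the completeness of $X$, rectifiable paths in a leaf lift uniquely from any point of the fiber. So each component of $\Xr$ is a Riemannian covering of its leaf.

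A component $L$ is {\it multiple} if $(F,N)$ takes the same value at a point of $L$ and at some other point of $X$. In that case {\it the universal cover of $L$ is stable}, by the following standard argument. Over a compact simply-connected domain of this cover, the two points determine two normal graphs in $M_n$. They are equally oriented and nowhere equal. Their normalized difference converges to a positive Jacobi function.

\subsection*{The structure near a singular point.}

Let $x$ be singular. Translate so that $F(x)=0$, and put $U=B(x,\delta)$.

\begin{lemma}\label{blow}
For small $r>0$ there are lines $\ell_r$ through $0$ with the following property. Suppose $r_k\to0$ and $\ell_{r_k}\to\ell$, and dilate by $1/r_k$. Then $F(U)$ becomes dense in $\rth$. Over any compact subset of $\rth-\ell$, the points of $U$ are eventually regular, $A\to0$ uniformly, and the tangent planes converge uniformly to $\ell^\perp$.
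\end{lemma}

\begin{proof}
Item 5 of Theorem~\ref{disks} and an argument by contradiction give, for each $\ve>0$, a number $\Lambda$ with the following property. Let $\Sigma$ be an $H$-disk through $0$ with boundary outside $\B(0,\Lambda)$ and $|A|(0)\ge\Lambda$. Then $\Sigma$ is $\ve$-dense in $\B(0,1/\ve)$. Moreover, for some line through $0$, at all points of $\Sigma\cap\B(0,1/\ve)$ at distance at least $\ve$ from the line, $|A|\le\ve$ and the normal makes an angle at most $\ve$ with the line.

For fixed $r<\delta_1\delta/\Lambda$, apply this to $r^{-1}(M_n(x_n,\delta_1\delta)-x_n)$ and take the limit in $n$. These disks come from subsets of $B(x_n,\delta/2)$. By \eqref{ca} they account for all points of $U$ with image near $0$. Now let $\ve=\ve(r)$ tend to zero slowly.
\end{proof}

It follows that $\ell_{\lambda r_k}\to\ell$ uniformly for $\lambda$ in compact subsets of $(0,\infty)$. By \eqref{ca}, a path starting in $U$ whose image stays close to $0$ cannot leave $U$. So, in the situation of the lemma, the piece of $\Xr$ through a point of $U$ converging to a point off $\ell$ can be continued as a multi-valued graph. Its domains exhaust the universal cover of $\ell^\perp-\{0\}$, and the graphs converge smoothly to a constant. We call these graphs {\it sheets}.

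A Lipschitz path $c\colon[0,t_0]\to U$ with $c(0)=x$ is {\it transverse} if
$$\liminf_{t\to0}\ \dist(F(c(t)),\ell_t)/t>0.$$
Any blow-up of such a path starts at $0$ and is tangent to planes parallel to $\ell^\perp$, so it lies in $\ell^\perp$.

\begin{lemma}\label{disk}
There is a smooth embedded minimal disk $\Delta$ through $0$ which contains the image of an initial arc of every transverse path. The annulus $\Delta^*=\Delta-\{0\}$ is covered infinitely many times by a connected open subset of $U\cap\Xr$.
\end{lemma}

\begin{proof}
We first construct a transverse path. By density there are points of $U$, with $|F|=r$ arbitrarily small, whose images make an angle at most $\pi/6$ with $\ell_r^\perp$. Follow the gradient line of $|F|$ outward from such a point. On a plane parallel to $\ell^\perp$, the sine of this angle is halved when $|F|$ doubles. By Lemma~\ref{blow}, the gradient line therefore continues up to a fixed radius, and at each radius $t$ it stays at distance at least $t/2$ from $\ell_t$. Parametrized by $|F|$, it is $2$-Lipschitz. Letting $r\to0$, the diagonal principle and \eqref{ca} give a transverse path.

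Now let $c$ be any transverse path. We use the sublinear growth argument of Colding and Minicozzi \cite{CM}. Continue the sheet through $c(t)$ once around $\ell_t$, in the positive sense relative to $N(c(t))$. Let $w(t)$ be the distance from $F(c(t))$ to the resulting local graph. Both graphs blow up to $\ell^\perp$, so $w(t)=o(t)$. By Lemma~\ref{basic}, $w$ is either identically zero or positive for small $t$.

Suppose it is positive. Along any sequence $t_k\to0$, the normalized separations between consecutive turns of the sheet through $c(t_k)$ subconverge, by Harnack's inequality, to a positive harmonic function on the universal cover of the punctured plane. This function is constant. Hence $w(t/2)/w(t)\to1$, which is incompatible with $w(t)=o(t)$. So $w\equiv0$.

The images of the sheets along $c$ therefore close up. They form an embedded minimal annulus $\Delta^*$, proper in a punctured ball about $0$, whose blow-ups are planes of multiplicity one. Its closure is stationary with density one at $0$, so it is a smooth disk $\Delta$ by Allard's theorem. Two minimal disks cannot meet at an isolated interior point. Hence, by Lemma~\ref{basic} and analyticity, the disks obtained from any two transverse paths agree near $0$.

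Let $\mathcal A$ be the component of $F^{-1}(\Delta^*)$ containing an initial arc of $c$, with $\Delta$ small. By \eqref{ca} it lies in $U$. Suppose it is a finite cover of $\Delta^*$, and fix small radii $r\ll r_0$. The annulus $\mathcal A\cap\{r\le|F|\le r_0\}$ is a smooth limit of embedded annuli in $M_n$, whose inner boundaries bound disks in $B(x_n,2r)$. Each annulus together with its disk contains $B(x_n,r_0/2)$. Letting $n\to\infty$ and then $r\to0$, we get $F(B(x,r_0/2))\subset\Delta$. By \eqref{ca}, this contradicts the density statement in Lemma~\ref{blow}.
\end{proof}

The next lemma replaces the connection loops between the columns of a parking garage structure in \cite{MPR}.

\begin{lemma}\label{conn}
Let $\sigma$ be a rectifiable path in $\rth$ whose endpoints are singular values and whose interior lies in a leaf. If $\sigma$ has infinitely many lifts to $X$ with the same normal $N$, then $V=\int_\sigma N\times dx$ is zero.
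\end{lemma}

\begin{proof}
Suppose that infinitely many lifts with a common normal share an endpoint $z$. We claim that infinitely many lifts with the opposite normal also have the endpoint $z$.

Choose an interior point $s$ of $\sigma$ close to that end, and take $m$ of the lifts. Their points over $s$ are represented by points of the disk $M_n(z_n,\delta_1\delta)$ on the normal line of the leaf at $s$. At these points the line crosses the disk in the same direction. The disk separates the ball in which it lies, so between any two of them there is an intersection point where the line does not cross in that direction.

In the limit we get $m-1$ points over $s$ with the opposite normal, within distance $\delta/2$ of $z$. They are distinct, because a small graph meets the line only once. The lifts through them have the endpoint $z$, by \eqref{ca}. As $m$ is arbitrary, the claim follows.

Singular fibers are finite. So infinitely many lifts with normal $N$ run from one point $z_0$ to one point $z_1$. By the claim, infinitely many lifts with normal $-N$ end at $z_1$, and infinitely many of those start at one point $z_2$. Then $Y(z_1)-Y(z_0)=V$ and $Y(z_1)-Y(z_2)=-V$.

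Applying the claim at $z_2$ and repeating, we obtain points $z_{2i}$ in a single finite fiber with $Y(z_{2i})=Y(z_0)+2iV$. Hence $V=0$.
\end{proof}

\begin{lemma}\label{plane}
The disk $\Delta$ lies in a plane $P_x$, and $P_x-\{F(x)\}$ is a leaf.
\end{lemma}

\begin{proof}
Let $E^*$ be the covering of the leaf containing $\Delta^*$ which corresponds to the cyclic group generated by a loop around the puncture. The annulus $\Delta^*$ lifts to $E^*$. Filling in its puncture with a point $o$ gives a simply-connected minimal surface $E$, with metric $g$.

By Lemma~\ref{disk}, the leaf is covered by a multiple component. So the universal cover of $E^*$, which is a cyclic cover, is stable. Cutting off a lifted test function along a long string of fundamental domains shows that $E^*$ is stable. Since a point has zero capacity, $E$ is stable. Let $\rho=e^\varphi>0$ solve $\Delta\rho=2K\rho$ on $E$, and put $\wh g=\rho^2g$.

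Let $\sigma$ be a divergent minimizing $\wh g$-geodesic from $o$, parametrized by $g$-arclength on $[0,T)$. We claim that $T=\infty$. If not, a lift of $\sigma$ converges in $X$, and its limit is singular because $\sigma$ diverges in $E$. By Lemmas~\ref{disk} and \ref{conn}, the unit speed curve
$$\Gamma(t)=\int_0^tN\times\sigma'$$
satisfies $\Gamma(0)=\Gamma(T)=0$.

The $g$-geodesic curvature of $\sigma$ is, up to sign, the derivative $\varphi_\perp$ of $\varphi$ normal to $\sigma$. Hence $|\Gamma''|^2\le\varphi_\perp^2-K$. Apply \eqref{jac} to the Jacobi field vanishing at $o$. With \eqref{Khat} this gives
$$j''+\tfrac34j'^2+|\Gamma''|^2\le0\quad\text{on }(0,T).$$
Multiply by $v^2$ and integrate by parts to get
$$\int|\Gamma''|^2v^2\le\int\big(2vv'j'-\tfrac34j'^2v^2\big)\le\tfrac43\int v'^2.$$
The resulting inequality holds for $v$ of compact support, and by approximation for all Lipschitz $v$ vanishing at $0$ and $T$. Take $v=|\Gamma|$. The component of $\Gamma$ normal to $\Gamma'$ has length $v\sqrt{1-v'^2}$, so
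$$T=-\int_0^T\Gamma\cdot\Gamma''\le\Big(\frac43\int_0^Tv'^2\Big)^{1/2}\Big(\int_0^T(1-v'^2)\Big)^{1/2}\le\frac T{\sqrt3}.$$
This contradiction proves the claim.

By Lemma~\ref{ode}, $\wh g$ is complete. It has nonnegative curvature, so $E$ is parabolic, and the positive superharmonic function $\rho$ is constant. Thus $K\equiv0$ and $g$ is complete, which means that $E$ is a plane.
\end{proof}

\subsection*{The global structure.}

Leaves do not cross, so all the planes $P_x$ are parallel. When there are singular points, we take these planes to be horizontal. Then each horizontal plane contains at most one singular value.

\begin{lemma}\label{mult}
The leaf of a multiple component $L$ is a plane, or is $P_x-\{F(x)\}$ for some singular point $x$.
\end{lemma}

\begin{proof}
If $L$ is complete, apply item 6 of Theorem~\ref{glob} to its universal cover. Otherwise, take a geodesic from a point of $L$ to a nearest point of the metric boundary of $L$. It converges in $X$ to a singular point $x$. Parametrize it by arclength from $x$ and call it $c$. By stability, $|A|\le C/t$ on the ball of radius $t/2$ about $c(t)$ in $L$. By Lemmas~\ref{disk} and \ref{plane}, it suffices to show that $c$ is transverse.

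If it is not, then $\dist(F(c(t_k)),\ell_{t_k})/t_k\to0$ for some $t_k\to0$. After dilation by $1/t_k$, small disks of a fixed size about $c(t_k)$ subconverge smoothly to a disk centered on $\ell$. By Lemma~\ref{blow} this disk is flat and orthogonal to $\ell$. Continuing radially along sheets, we extend the approximating disks to single-valued graphs in $\Xr$ over disks of radius $3$. For large $k$ such a graph contains the ball of radius $2$ about $c(t_k)$ in the dilated metric of $X$. It therefore contains the singular point $x$, which is absurd.
\end{proof}

\begin{lemma}\label{horiz}
If a component $L$ of $\Xr$ has a singular point $x$ in its closure, then $F(L)\subset P_x$.
\end{lemma}

\begin{proof}
Suppose not. We may assume that $F(x)=0$, that $P_x=\{x_3=0\}$ and that $x_3(L)=(0,b)$, where $0<b\leq\infty$.

By Lemmas~\ref{plane} and \ref{mult}, a singular value, or a point with three or more preimages, lies on a horizontal plane which is the closure of a leaf. No such plane has its height in $(0,b)$, since $F(L)$ would cross it. So all points of the slab $\{0<x_3<b\}$ have finite fibers consisting of regular points. By \eqref{P}, $F|_L$ is a proper map into this slab.

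The function $h=x_3+iY_3$ is continuous on the galaxy of $x$, and holomorphic or antiholomorphic on $L$. Let $Z\subset i\R$ be the finite set of its values at the points of this galaxy over $0$. We claim that
\begin{equation}\label{Z}
y_k\in L,\quad F(y_k)\to z\in P_x\quad\Longrightarrow\quad\dist(h(y_k),Z)\to0 .
\end{equation}
If $z=0$, this follows from \eqref{P}. If $z\neq0$, fix $r\in(0,|z|)$. By Lemma~\ref{basic}, the curvature is bounded over a neighborhood of the segment from $z$ to $rz/|z|$. So $L$ continues from $y_k$ along this segment as a graph, and these graphs converge smoothly to $P_x$. Since $|\nabla Y_3|=|\nabla x_3|$, the change in $h$ along the segment tends to zero. Letting $r\to0$ slowly with $k$ reduces \eqref{Z} to the case $z=0$.

Fix $\ve\in(0,b)$ and $s>0$. On $L\cap\{x_3\le\ve\}$, consider the harmonic function
$$u=\ve-x_3-s\sum_{\zeta\in Z}\log\frac{|h-\zeta-2\ve|}{|h-\zeta|}\ \le\ \ve-x_3.$$
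Suppose that $u$ is positive somewhere. Choose a regular value $t>0$ which it attains, and let $\Omega$ be a component of $\{u\ge t\}$. On $\Omega$ we have $x_3\le\ve-t$, so $\Omega\ne L$, and $h$ stays away from $Z$. By \eqref{Z} and the properness of $F|_L$ in the slab, $\Omega$ is properly immersed in $\rth$.

Now $u$ is bounded on $\Omega$ and equals $t$ on $\partial\Omega$. By item 4 of Theorem~\ref{glob}, $u\equiv t$ on $\Omega$, which is impossible for a regular value. Hence $u\le0$. Letting $s\to0$ gives $x_3\ge\ve$ on $L$, a contradiction.
\end{proof}

\noindent{\bf Proof of Theorem~\ref{inj}.}
Let $X_0$ be the galaxy of the constant sequence $0$. The loops $\gamma_n$ converge to a unit speed loop $\gamma\colon[0,2]\to X_0$, whose subarcs of length less than $\frac12$ are minimizing.

Suppose first that $X_0$ has no singular points. Then it is a complete minimal surface with injectivity radius at least $\frac12$. It contains a geodesic loop and has $K\le0$, so it is not simply-connected. By Lemma~\ref{mult} it is not multiple, and so it covers its leaf $L_0$ with degree at most two.

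The leaf $L_0$ is complete with $K\leq0$. The square of a geodesic loop in it is therefore noncontractible, and it lifts to a loop in $X_0$. So $L_0$ has injectivity radius at least $\frac14$. By item 1 of Theorem~\ref{glob}, $L_0$ is properly embedded, hence orientable. As $X_0$ is not multiple, the covering has degree one. The map $Y$ then shows that $L_0$ has zero flux. This contradicts Theorem~\ref{proper}.

Suppose now that $X_0$ has a singular point. Then every component of $X_0\cap\Xr$ has a singular point in its closure, and is horizontal by Lemma~\ref{horiz}. On an interval where $\gamma$ is regular, $F\circ\gamma$ is a horizontal straight segment. Such a segment is not closed, and it cannot join two singular values. So the set of $t$ for which $\gamma(t)$ is singular is a nonempty interval $[t_0,t_1]$, and $\gamma(t_0)$ and $\gamma(t_1)$ have the same height as $\gamma(0)$.

By \eqref{ca}, $F\circ\gamma$ is locally injective on $[t_0,t_1]$. A horizontal plane contains at most one singular value, so $x_3\circ\gamma$ is also locally injective there. This forces $t_0=t_1$, and then $0<t_0<2$ because $\gamma$ is closed. The two arcs of $\gamma$ from $\gamma(0)=\gamma(2)$ to $\gamma(t_0)$ are now lifts of the same segment from the same regular point. They coincide, so $\gamma$ is not minimizing near $t_0$. This last contradiction proves the theorem.\qed

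\section{Proofs of the main theorems.}

\noindent{\bf Proof of Theorem~\ref{C}.}
A minimal surface with zero flux satisfies \eqref{star}. By Theorem~\ref{inj} it has positive injectivity radius, so it is proper by item 1 of Theorem~\ref{glob}. Theorem~\ref{proper} now applies.\qed

\medskip\noindent{\bf Proof of Theorem~\ref{A}.}
Let $M$ be complete, embedded and not rigid. By Lemma~\ref{short}, it is orientable and satisfies \eqref{star}. If $H=0$, then $M$ is a helicoid by Theorem~\ref{C}, since planes are rigid. If $H>0$, then $M$ has positive injectivity radius by Theorem~\ref{inj}. Items 1 and 6 of Theorem~\ref{disks} then bound its curvature, and Theorem~\ref{bdd} gives a contradiction.\qed

\medskip\noindent{\bf Proof of Theorem~\ref{B}.}
Let $\sigma$ be an isometry of $M$. Composing $\sigma$ with the inclusion gives an isometric immersion with mean curvature $\pm H$. If $M$ is not a helicoid, Theorem~\ref{A} shows that $\sigma$ extends.

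The helicoid $(s\cos t,s\sin t,t)$ has the metric $ds^2+(1+s^2)dt^2$. Its isometries preserve the axis $s=0$, where $|K|$ is largest, so they are the maps $(s,t)\mapsto(\pm s,\pm t+c)$. All of these are induced by isometries of $\rth$.\qed

\begin{remark}
Embeddedness cannot be dropped from Theorem~\ref{A}, even when $H\ne0$ and the surface is not simply-connected. Certain nodoids are not rigid \cite{MT}, and further complete immersed cylinders which are not rigid are constructed in \cite{HSS}.
\end{remark}

\begin{remark}
For a properly embedded minimal surface of positive genus, the existence of a curve with nonzero flux, and hence rigidity, uses only Lemmas~\ref{key}--\ref{area} and the regularity of area minimizers. In particular, this case does not depend on Theorem~\ref{disks}.
\end{remark}

\end{document}
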